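\documentclass{amsart}
\usepackage{amssymb}

\title[Totally real embeddings bounding no holomorphic curve]{On totally real embeddings bounding no holomorphic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that a closed connected manifold of dimension $n\geq3$ which admits a totally real embedding into $\C^n$ also admits one to which no compact Riemann surface of any genus, and no bounded analytic curve, is attached.
This applies to every closed orientable connected $3$-manifold, and in particular to the $3$-sphere.
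\end{abstract}

\maketitle

\section{Introduction}

In this paper, we consider the following existence problem: does every closed totally real $n$-dimensional submanifold of $\C^n$ contain the boundary of a non-constant compact holomorphic curve?
Such a submanifold is never polynomially convex~\cite{St07}, and an attached curve is the classical explanation of a non-trivial hull.
M.~Gromov produced an attached disk whenever the submanifold is Lagrangian~\cite{Gr85}.
H.~Alexander adapted this method to orientable totally real submanifolds and found a non-constant bounded holomorphic disk which is attached except possibly at one boundary point~\cite{Al96}.
He later showed that the exception is necessary: some totally real torus in $\C^2$ bounds no disk~\cite{Al99}.
That torus does bound an annulus, and J.~Duval and D.~Gayet proved that a generic unknotted totally real torus in the unit sphere of $\C^2$ bounds a disk or an annulus~\cite{DuG14}.
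Recently, G.~Dimitroglou Rizell and M.~Lawrence found closed surfaces in $\C^2$ with no attached compact Riemann surface, but these surfaces have complex tangencies~\cite{DL25}.
Totally real submanifolds with a non-trivial hull and no attached curve are known when their dimension is less than $n$~\cite{AW}.
To our knowledge, the problem has remained open for every $n\geq2$, and for the $3$-sphere it has remained open even for disks, compare~\cite{Fo90}.
Here we answer it in the negative for all $n\geq3$, on every connected manifold for which it can be posed.

We fix some terminology.
Manifolds, embeddings, and plurisubharmonic functions are of class $C^\infty$.
A \textit{bounded curve} is a non-empty bounded set $A\subset\C^n$ which is a closed analytic subset of pure dimension one of some open set.
We write $bA=\overline{A}\setminus A$, and we say that $A$ is \textit{attached} to a set $S$ if $bA\subset S$.
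Suppose that $S$ is a closed totally real submanifold and that $u$ is a non-constant continuous map from a compact connected bordered Riemann surface to $\C^n$, holomorphic in the interior and with boundary values in $S$.
By the proper mapping theorem, the part of the image of $u$ outside $S$ is a bounded curve attached to $S$.
Hence the next theorem excludes all such maps.

\begin{theorem}\label{Main}
Let $M$ be a closed connected manifold of dimension $n\geq3$ and $f_0\colon M\to\C^n$ a totally real embedding.
Then $f_0$ is homotopic, through totally real immersions, to a totally real embedding $f\colon M\to\C^n$ such that no bounded curve is attached to $f(M)$.
In particular, every closed orientable connected $3$-manifold admits a totally real embedding into $\C^3$ which bounds no compact Riemann surface.
\end{theorem}

We follow the scheme by which T.~Yoshiyasu~\cite{Yo19}, building on~\cite{EEMS13}, constructed non-orientable Lagrangian submanifolds of $\C^3$.
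He takes a Lagrangian disk with one double point bounded by a stabilized Legendrian knot, resolves the double point, spins the result to a filling of a loose Legendrian torus, and closes it with a Lagrangian cap of Y.~Eliashberg and E.~Murphy~\cite{EM13}.
An exact cap confines all attached curves to the region of the filling, as in~\cite{Di15} and~\cite[Lemma~7.2]{AS10}.
It is therefore enough to find a filling which carries no curve, and this is our contribution.

\begin{theorem}\label{filling}
For every $n\geq3$, there exist a strictly plurisubharmonic function $\Psi\colon\C^n\to[0,\infty)$ and a sublevel set $W=\{\Psi\leq c\}$, $c>0$, with the following properties.
\begin{enumerate}
\item The critical points of $\Psi$ in $W$ are its zeros, and they form an $(n-2)$-torus.
Outside a compact set, $\Psi(Z)$ is an affine function of $|Z|^2$.
\item A loose Legendrian $(n-1)$-torus in $\partial W$ admits a totally real filling $F\subset W$, diffeomorphic to $T^{n-2}\times D^2$, to which no bounded curve is attached.
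\item The inclusion $F\to\C^n$ is homotopic, through totally real immersions, to an embedding into $\R^n$.
\end{enumerate}
\end{theorem}

To obtain $F$, we spin the disk without resolving its double point, and then separate the two sheets by running a flow for a short imaginary time.
This is related to the removal of double points from a product in~\cite{ALP94}.
Any attached curve turns out to yield a closed orbit of the flow.
For $n\geq4$, an irrational rotation of the torus would avoid closed orbits.
To include $n=3$, we use the real analytic counterexample to the Seifert conjecture of G.~Kuperberg and K.~Kuperberg~\cite{Ku94,KK96}.

\begin{remark}
We do not settle the case $n=2$.
Nor do we decide whether a generic totally real embedding bounds a curve.
\end{remark}

\section{Proof of Theorems}

\subsection{Construction of a totally real filling}

This section is devoted to Theorem~\ref{filling}.
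We begin with our conventions and with two ways of locating a bounded curve.

\begin{definition}
We denote by $J$ the complex structure of $\C^n$ and put $d^c\phi=-d\phi\circ J$, so that $d^cx=dy$ and $d^cy=-dx$ for a holomorphic function $x+iy$.
A strictly plurisubharmonic function $\Psi$ defines the K\"ahler form $dd^c\Psi$ and the Liouville form $d^c\Psi$.
The corresponding Liouville field is the gradient of $\Psi$ for the K\"ahler metric, and $d^c\Psi$ is a contact form on each regular level set.
Let $W$ be a compact regular sublevel set.
A \textit{totally real filling} of a Legendrian submanifold $\Lambda\subset\partial W$ is a compact totally real $n$-dimensional submanifold $F\subset W$ with $\partial F=F\cap\partial W=\Lambda$ which is tangent to the Liouville field near $\Lambda$.
\end{definition}

The following lemma is of a standard kind, compare~\cite{Ch82}.
We include a proof because no regularity of $A$ along $bA$ is assumed.

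\begin{lemma}\label{stokes}
Let $A$ be a bounded curve and $\phi$ a plurisubharmonic function on an open set $O\supset\overline{A}$.
\begin{enumerate}
\item The set $bA$ is non-empty, and $\phi\leq\max_{bA}\phi$ on $A$.
\item Suppose that $A$ is attached to a totally real submanifold $S$ which is closed in $O$, and that $d^c\phi|_S$ is exact.
Then $dd^c\phi$ restricts to zero on the regular part of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t>0$, the function $\phi+t|Z|^2$ has no local maximum on $A$.
Letting $t\to0$ gives (1).

For (2), we replace $A$ by its dense open subset $A\setminus S$.
We first show that $A$ has finite area.
The function $\varrho=\operatorname{dist}(\cdot,S)^2$ is smooth and strictly plurisubharmonic on a neighborhood of the compact set $bA$.
Let $\chi\geq0$ be compactly supported in this neighborhood and equal to $1$ near $bA$.
Choose smooth convex non-decreasing functions $\kappa_j$ on $[0,\infty)$ which vanish near $0$ and satisfy $\kappa_j'=1$ on $[1/j,\infty)$.
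Stokes' theorem for analytic sets gives
\[
\int_{A\cap\{\varrho>1/j\}}\chi\,dd^c\varrho\leq\int_A\chi\,dd^c\kappa_j(\varrho)=\int_A\kappa_j(\varrho)\,dd^c\chi.
\]
The last integral is bounded independently of $j$, because $0\leq\kappa_j(\varrho)\leq\varrho$ and the support of $d\chi$ meets $A$ in a compact set.
Thus the area is finite.

Extending a primitive of $d^c\phi|_S$ with suitable normal derivatives, we obtain a function $h$ on $O$ such that the form $\vartheta=d^c\phi-dh$ vanishes at every point of $S$.
Then $|\vartheta|\leq C\sqrt{\varrho}$ on $\overline{A}$.
Let $\chi_j$ be cutoff functions which vanish near $bA$, are equal to $1$ on $A\cap\{\sqrt{\varrho}\geq1/j\}$, and satisfy $|d\chi_j|\leq Cj$.
We have
\[
0\leq\int_A\chi_j\,dd^c\phi=-\int_Ad\chi_j\wedge\vartheta\leq C^2\operatorname{area}\bigl(A\cap\{\sqrt{\varrho}\leq1/j\}\bigr).
\]
The right-hand side tends to zero.
Since $dd^c\phi$ is non-negative on $A$, it vanishes there.
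\end{proof}

Our first ingredient is the immersed disk of~\cite{Yo19}.
We need it in the form of a two-valued graph over a planar domain.
Put
\[
k(u)=(1-u^2)^{3/2}\Bigl(1-\frac65(1-u^2)\Bigr),\qquad |u|\leq1,
\]
and let $K$ be the Legendrian knot in the standard contact space $J^1((-2,2))$ with front $z=\pm k(u)$.
Up to scaling, it is the knot $K_2$ of~\cite{Yo19}.
It is an unknot whose front has two cusps and two negative crossings.
Its Thurston--Bennequin invariant is therefore $-3$, and it is stabilized~\cite{EF09}.

\begin{prop}\label{disk}
There exist a smoothly bounded closed domain $\Omega\subset\R^2$ diffeomorphic to a half-plane, a function $H\colon\Omega\to\R$ smooth in the interior, and a number $R>6$ such that
\begin{enumerate}
\item near $\partial\Omega$, the function $H$ is the $\frac32$-th power of a defining function of $\Omega$;
\item the disk $\{|x|\leq4\}$ lies in $\operatorname{Int}\Omega$, and $H=H(0)+\frac12(x_1^2-x_2^2)$ on it;
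\item the origin is the only critical point of $H$ in $\operatorname{Int}\Omega$; and
\item in polar coordinates $(r,u)$ on $\{|x|\geq R-2\}$, we have $\Omega=\{|u|\leq1\}$ and $H=\mu(r)k(u)$, where $\mu>0$ and $\mu'>0$.
\end{enumerate}
Given any $m>0$, we can also arrange, without changing $R$, that $H$ is homogeneous of degree $m$ on $\{|x|\geq R-1\}$.
\end{prop}

\begin{proof}
We choose smooth non-decreasing functions $\gamma,\alpha\colon\R\to\R$ such that
\begin{enumerate}
\item[$\bullet$] $\gamma(t)=t$ for $t\leq\frac12$ and $\gamma(t)=1$ for $t\geq2$;
\item[$\bullet$] $\alpha(t)=0$ for $t\leq2$ and $\alpha(t)=\frac65$ for large $t$; and
\item[$\bullet$] $\alpha'\leq\frac14$, with equality wherever $\frac12\leq\alpha\leq1$.
\end{enumerate}
On the $(t,u)$-plane, we put
\[
b=\gamma(t)-u^2,\qquad\Omega=\{b\geq0\},\qquad H=e^tb^{3/2}(1-\alpha b).
\]
Property (1) is clear.
At interior points with $t\leq2$, we have $\partial_tH>0$.
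For $t\geq2$,
\[
\partial_tH=e^tb^{3/2}\bigl(1-(\alpha+\alpha')b\bigr),\qquad
\partial_uH=-e^tu\,b^{1/2}(3-5\alpha b).
\]
If $\alpha b=\frac35$, then $(\alpha+\alpha')b\leq\frac35+\frac14<1$.
Hence an interior critical point satisfies $u=0$ and $\alpha+\alpha'=1$, that is, $\alpha=\frac34$.
There is exactly one such point, and the Hessian there is $e^t\operatorname{diag}(-\frac14,\frac34)$.

We carry $\Omega$ into the $x$-plane by $(t,u)\mapsto e^t(\cos u,\sin u)$.
Then $H=rk(u)$ for large $r$.
By the Morse lemma and the disk theorem, a compactly supported diffeomorphism moves the critical point to the origin and brings $H$ near it to the form in (2).
Replacing $H(x)$ by $\lambda^2H(x/\lambda)$ for a large $\lambda$, we obtain (1)--(4) for some $R$.

Finally, $k$ and $k'$ have no common zero in $(-1,1)$.
Thus we may replace $\mu$ by any function with positive derivative which agrees with it near $R-2$.
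We take one which is a multiple of $r^m$ for $r\geq R-1$.
\end{proof}

For $\lambda>0$, the set
\[
\Delta_\lambda=\{x+iy\in\C^2\mid x\in\Omega,\ y=\pm\lambda\nabla H(x)\}
\]
is the image of a Lagrangian immersion of the double of $\Omega$, which is a plane.
The two sheets join smoothly over $\partial\Omega$ by (1), and the origin is the only double point by (3).

The second ingredient is a foliation.
On $T^{n-2}\times\R^2$ with coordinates $(\theta,x)$, where $T^{n-2}=(\R/\Z)^{n-2}$, we consider the vector field
\[
v=\frac{\partial}{\partial\theta_1}+x_1\frac{\partial}{\partial x_1}-x_2\frac{\partial}{\partial x_2}.
\]

\begin{lemma}\label{plug}
There exist an embedding of $T^{n-2}\times\{|x|<R+2\}$ onto an open set $N\subset\R^n$ and an oriented real analytic $1$-dimensional foliation $\mathcal{F}$ of $N$ without closed leaves such that, on $\{|x|>\frac12\}$, the embedding is real analytic and $\mathcal{F}$ is directed by $v$.
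\end{lemma}

\begin{proof}
We use the real analytic aperiodic plug of~\cite{KK96}.
Given a closed leaf of an oriented real analytic $1$-dimensional foliation of a $3$-manifold, the plug can be inserted in any open ball meeting this leaf.
The result is a real analytic manifold with an oriented real analytic foliation, in which the given leaf is broken and no new closed leaf appears.
The underlying smooth manifold is unchanged, and so are the analytic structure and the foliation outside a compact subset of the ball.

For $n=3$, the only closed orbit of $v$ is $\{x=0\}$.
We break it in a ball contained in $\{|x|<\frac12\}$.
For $n>3$, we take the product of the result with $T^{n-3}$, foliated by points.
The smooth manifold $T^{n-2}\times\R^2$ embeds into $\R^n$ as a tubular neighborhood of a torus.
By Grauert's theorem~\cite{Gra58}, this embedding can be $C^1$-approximated on $\{|x|\leq R+2\}$ by one which is real analytic for the new analytic structure.
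\end{proof}

Near each point of $N$, a real analytic foliation chart extends to holomorphic coordinates $(p,q)\in\C^{n-1}\times\C$ in which $N$ is the real locus and the leaves are given by $p=\mathrm{const}$.
Two choices of $p$ differ by the complexification of a real analytic diffeomorphism.
Hence the sets $\{\operatorname{Im}p=0\}$ define the germ along $N$ of an $(n+1)$-dimensional submanifold $\Sigma\subset\C^n$.
It is foliated by the complex curves $p=\mathrm{const}$, whose tangent lines are the only complex lines tangent to $\Sigma$.

\begin{lemma}\label{defining}
Every compact subset of $N$ has a neighborhood in $\C^n$ on which $\Sigma$ is the zero set of a plurisubharmonic function $\phi_0\geq0$.
\end{lemma}

\begin{proof}
Put $D=\operatorname{dist}(\cdot,\Sigma)^2$, $\rho=|\operatorname{Im}Z|^2$, and $\phi_0=(1+C\rho)D$.
We work in finitely many charts $(p,q)$, write a tangent vector as $\xi=(\xi_p,\xi_q)$, and denote the Levi form by $\mathcal{L}$.
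The function $D$ is a positive definite quadratic form in $\operatorname{Im}p$ with smooth coefficients.
Differentiating it and absorbing the mixed terms, we find constants $c_0,C_0>0$ such that, near the compact set,
\[
\mathcal{L}D(\xi)\geq c_0|\xi_p|^2-C_0D|\xi|^2,\qquad
|\partial D(\xi)|\leq C_0\bigl(\sqrt{D}\,|\xi_p|+D|\xi|\bigr),
\]
and $\mathcal{L}\rho(\xi)\geq c_0|\xi|^2$.
Fix $C$ with $c_0C\geq2C_0+1$.
Where $C\rho\leq1$, we obtain
\[
\mathcal{L}\phi_0(\xi)\geq c_0|\xi_p|^2+D|\xi|^2-2CC_0|\partial\rho|\bigl(\sqrt{D}\,|\xi_p||\xi|+D|\xi|^2\bigr).
\]
Since $\partial\rho$ vanishes on $N$, this is non-negative on a sufficiently small neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{filling}]
First, we choose coordinates.
We extend $(\theta,x)$ from $N$ to a smooth map
\[
(\zeta,w)=(\theta+is,x+iy)\in(\C/\Z)^{n-2}\times\C^2
\]
which has complex linear differential along $N$ and is holomorphic on $\{|x|>1\}$.
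It is obtained by patching the holomorphic extension with a first-order extension.
This map is a smooth chart near $N$, in which $N=\{s=0,\ y=0\}$.

Since $\mathcal{F}$ is oriented, there is a smooth vector field on $\Sigma$ which is tangent to the complex leaves, is transverse to $N$, and generates the flow of $v$ in imaginary time on $\{|x|>\frac54\}$.
Put $N'=N\cap\{|x|<4\}$.
For a small $\sigma_0>0$, the flow of this field defines an embedding $E\colon N'\times(-\sigma_0,\sigma_0)\to\Sigma$ such that
\begin{equation}\label{E}
E(\theta,x,\sigma)=(\theta+i\sigma e_1,\ e^{i\sigma}x_1,\ e^{-i\sigma}x_2)\quad\text{for }|x|\geq\tfrac32,
\end{equation}
where $e_1=(1,0,\dots,0)$.
From now on, $\Sigma$ denotes the image of $E$.
Its complex leaves are the sets $E(\ell\times(-\sigma_0,\sigma_0))$, where $\ell$ is a leaf of $\mathcal{F}|_{N'}$.
We fix $0<\delta<1$ so small that the tube
\[
U=\{|x|<R+1,\ |s|^2+|y|^2<\delta^2\}
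\]
is relatively compact in our chart, the function $|s|^2+|y|^2$ is strictly plurisubharmonic near $\overline{U}$, and Lemma~\ref{defining} gives a function $\phi_0$ on $U\cap\{|x|<3\}$.

Next, we construct $\Psi$.
A compact subset of $\R^n$ is polynomially convex, so $N\cap\{|x|\leq R\}$ has a compact polynomially convex neighborhood $P\subset U$.
For a sufficiently small $\eta>0$, the function
\[
\psi=|s|^2+|y|^2+\eta|x|^2
\]
is strictly plurisubharmonic on $U$, and the set $W=\{\psi\leq c\}$, where $c=\eta R^2$, is contained in $\operatorname{Int}P$.
There is a plurisubharmonic exhaustion function $\psi_0\geq0$ on $\C^n$ which vanishes exactly on $P$ and is strictly plurisubharmonic elsewhere~\cite[Theorem~1.3.8]{St07}.
Let $\chi\geq0$ be compactly supported in $U$ and equal to $1$ near $P$.
For a large constant $C$, the function $\chi\psi+C\psi_0$ is strictly plurisubharmonic on $\C^n$, equal to $\psi$ on $P$, and greater than $c$ outside $W$.
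Take $r_0$ with $\overline{U}\subset\{|Z|<r_0\}$.
We define $\Psi$ on $\{|Z|\leq2r_0\}$ as a regularized maximum of this function and $C'(|Z|^2-r_0^2)$, with $C'$ large, and outside that ball as $C'(|Z|^2-r_0^2)$.
Then $W=\{\Psi\leq c\}$, and property (1) holds.

We now define the filling.
We apply Proposition~\ref{disk} with $m=1+1/\eta$, and choose a cutoff function $\beta$ equal to $1$ on $[0,3]$ and to $0$ near $[4,\infty)$.
For a small $\eps>0$, we define $\widetilde{F}\subset U$ by
\begin{align*}
\widetilde{F}&=E(N'\times\{\eps,-\eps\})&&\text{on }\{|x|<3\},\\
\widetilde{F}&=\bigl\{x\in\Omega,\ (s,y)=\pm\bigl(\eps\beta(|x|)e_1,\ (\tan\eps)\nabla H(x)\bigr)\bigr\}&&\text{on }\{|x|>2\}.
\end{align*}
The two definitions agree on the overlap by \eqref{E} and Proposition~\ref{disk}~(2).
The first part consists of two disjoint hypersurfaces of $\Sigma$ transverse to the complex leaves, so it is embedded and totally real.
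The second part is fibered by the holomorphic map $w$ over an embedded portion of $\Delta_{\tan\eps}$, and each fiber is a single torus $\{s=\mathrm{const}\}$.
Thus it is also embedded and totally real.
For small $\eps$, the submanifold $\widetilde{F}$ is closed in $U$, and $\psi<c$ on $\widetilde{F}\cap\{|x|\leq R-\frac12\}$.

On $\{|x|>1\}$, we have
\begin{equation}\label{liouville}
d^c\psi=d(2\eta\,x\cdot y)-2(1+\eta)\,y\cdot dx-2s\cdot d\theta.
\end{equation}
On $\widetilde{F}\cap\{|x|\geq R-1\}$, we have $s=0$, $y\cdot dx=\pm(\tan\eps)\,dH$, and $x\cdot y=\pm m(\tan\eps)H$.
Since $\eta m=1+\eta$, the form $d^c\psi$ vanishes on this part of $\widetilde{F}$.
Hence this part is Lagrangian and tangent to the Liouville field of $\psi$, along which both $\psi$ and $|x|$ increase.
It follows that $F=\widetilde{F}\cap W$ is a totally real filling, diffeomorphic to $T^{n-2}\times D^2$, of a Legendrian torus $\Lambda\subset\partial W$.
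To obtain property (3), we shrink the factor $D^2$ into a small disk in the upper sheet over $\{2<|x|<3\}$, and then move the resulting subset of $E(N'\times\{\eps\})$ to $N'$ by decreasing the last variable of $E$.

We check that $\Lambda$ is loose.
By \eqref{liouville}, the hypersurface $\{|x|=R\}$ of $(\C/\Z)^{n-2}\times\C^2$ is the contact manifold $J^1(T^{n-2}\times S^1)$, with $z=2\eta\,x\cdot y$.
The Liouville flow gives a contactomorphism, independent of $\eps$, from a neighborhood of $N\cap\partial W$ in $\partial W$ to a neighborhood $V$ of the zero section.
It takes $\Lambda$ to the Legendrian torus with front
\[
z=\pm2\eta R\mu'(R)(\tan\eps)\,k(u).
\]
This is the image of $T^{n-2}\times K\subset T^*T^{n-2}\times J^1((-2,2))$ under a fiberwise dilation whose factor tends to zero with $\eps$.
A loose chart~\cite{Mu12} is the product of a zigzag in a $3$-dimensional box with the zero section in a sufficiently large box in $T^*\R^{n-2}$.
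Since $K$ is stabilized, $T^{n-2}\times K$ has a relatively compact loose chart, compare~\cite{DG14}.
For small $\eps$, the dilation carries this chart into $V$.
We fix such an $\eps$.

It remains to exclude a bounded curve $A$ attached to $F$.
Lemma~\ref{stokes}~(1) for $\Psi$ shows that $\overline{A}\subset W\subset U$.
Let $\kappa$ be a smooth convex function with $\kappa=0$ on $[0,5]$ and $\kappa'=1$ on $[6,\infty)$, and put $\phi_1=\kappa(|w|^2)$.
As $\delta<1$, this function vanishes on $U\cap\{|x|\leq2\}$, so it is plurisubharmonic on $U$.
We claim that $d^c\phi_1$ is exact on $\widetilde{F}$.
Over $\{|x|\leq4\}$, the two sheets of $\Delta_{\tan\eps}$ are contained in linear Lagrangian planes, on which $d^c|w|^2$ vanishes.
On the rest of $\Delta_{\tan\eps}$, we have $\kappa'(|w|^2)=1$.
Thus $d^c\phi_1$ and $d^c|w|^2$ have the same pull-back to the immersed Lagrangian plane $\Delta_{\tan\eps}$.
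This closed form has a primitive, which is constant on each of the two sheets over $\{|x|\leq4\}$.
We pull it back by $w$ to $\widetilde{F}\cap\{|x|>2\}$ and extend it to $\widetilde{F}$ by these two constants.
This proves the claim.

By Lemma~\ref{stokes}~(2), the map $w$ has a constant value $w_0$ on any irreducible component $A'$ of $A\cap\{|w|^2>6\}$.
Such a component is a bounded curve attached to $F\cap\{w=w_0\}$, and $s$ is constant on the latter set.
Lemma~\ref{stokes}~(1) for the pluriharmonic functions $\pm s_j$ shows that $s$ is constant on $A'$.
Then $A'$ lies in a totally real torus, which is impossible.
Therefore,
\[
\overline{A}\subset U\cap\{|w|^2\leq6\}\subset U\cap\{|x|<3\}.
\]
In particular, $bA\subset E(N'\times\{\eps,-\eps\})\subset\Sigma$.
Applying Lemma~\ref{stokes}~(1) to $\phi_0$, we obtain $\overline{A}\subset\Sigma$.
The regular part of $A$ is then tangent to the complex leaves of $\Sigma$, so the germ of $A$ at each of its points is the germ of a leaf.

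Choose $\sigma\neq\pm\eps$ such that the set
\[
\Gamma=\{a\in N'\mid E(a,\sigma)\in A\}
\]
is non-empty.
By the preceding paragraph, $\Gamma$ is a $1$-dimensional submanifold without boundary tangent to $\mathcal{F}$.
It is compact, because $\overline{A}$ is a compact subset of $\Sigma$ and $bA$ does not meet $E(N'\times\{\sigma\})$.
Its components are thus closed leaves of $\mathcal{F}$, in contradiction with Lemma~\ref{plug}.
This proves property (2).
\end{proof}

\begin{remark}
For $n\geq4$, the plug can be avoided.
If we replace $e_1$ by $(1,\sqrt2,0,\dots,0)$, and $\partial/\partial\theta_1$ by the corresponding constant field, then $v$ itself has no closed orbit.
\end{remark}

\subsection{Construction of a totally real embedding}

We now deduce Theorem~\ref{Main} by closing the filling $F$ with an exact Lagrangian cap.
Let $\Psi$, $W$, and $F$ be as in Theorem~\ref{filling}, and put $\Lambda=\partial F$ and $T=\Psi^{-1}(0)$.
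The manifold $X=\C^n\setminus T$ with the form $d^c\Psi$ is a Liouville manifold with negative end $W\setminus T$, in the sense of~\cite{EM13}.
It is simply connected, since $T$ has codimension $n+2$.
Its Liouville flow is complete, and outside a ball its symplectic form is a constant multiple of the standard one.

For a self-transverse immersion of a connected $n$-manifold into $\C^n$ with finitely many double points, the \textit{self-intersection number} is the algebraic count of these points.
It is an integer if $n$ is even and the manifold is orientable, and a residue modulo two otherwise.
We first produce an immersed cap.

\begin{lemma}\label{immcap}
Let $M$ and $f_0$ be as in Theorem~\ref{Main}.
There exist an embedding $F\subset M$, with $L=M\setminus\operatorname{Int}F$ connected, and an immersion $f_1\colon M\to\C^n$ such that
\begin{enumerate}
\item $f_1$ is homotopic to $f_0$ through totally real immersions;
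\item $f_1|_F$ is the inclusion of $F$ in $W$, and $f_1(\operatorname{Int}L)\subset\C^n\setminus W$; and
\item $f_1|_L$ is a self-transverse exact Lagrangian immersion of self-intersection number zero, tangent to the Liouville field near $\partial L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We identify an open ball in $M$ with $\R^n$ and place $F$ in it by the embedding of Theorem~\ref{filling}~(3).
Since $F$ is a tubular neighborhood of a submanifold of codimension two, $L$ is connected, and it is orientable if and only if $M$ is.
On the ball, the complexified differential of $f_0$ is homotopic to that of the inclusion $\R^n\subset\C^n$.
By Theorem~\ref{filling}~(3) and homotopy extension, it is homotopic on $M$ to a trivialization $\Phi$ of $TM\otimes\C$ which agrees on $F$ with the complexified differential of the inclusion $F\subset W$.

We extend this inclusion to a collar of $\partial L$ in $L$ by the Liouville flow, and we let $\Phi$ agree with its differential there as well.
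We then extend it to a map $L\to\C^n$.
A generic extension misses $T$, because $n+(n-2)<2n$.
Using the Liouville flow away from the collar, we push the image of $\operatorname{Int}L$ out of $W$.
Since $dd^c\Psi$ is K\"ahler, the totally real monomorphism $\Phi|_{TL}$ deforms to a Lagrangian one relative to the collar.

We apply the relative $h$-principle for Legendrian immersions~\cite[Chapter~16]{EM02} in $(\C^n\setminus W)\times\R$, with the contact form $dz-d^c\Psi$ and with $z=0$ on the collar.
After projection and a small exact perturbation, we obtain a self-transverse exact Lagrangian immersion of $L$ in the prescribed formal class, unchanged near $\partial L$.
Together with the inclusion of $F$, it defines $f_1$.

The complexified differentials of $f_0$ and $f_1$ are homotopic trivializations.
Hence (1) follows from the $h$-principle for totally real immersions~\cite[Chapter~19]{EM02}.
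The self-intersection number is invariant under regular homotopy and $f_0$ is an embedding, so this number vanishes for $f_1$.
By (2), all double points of $f_1$ are double points of $f_1|_L$, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
We use the following result~\cite[Theorem~2.3]{EM13}.
Let $X$ be a simply connected Liouville manifold of dimension $2n\geq6$ with a negative end.
Let $g$ be a proper self-transverse exact Lagrangian immersion of a connected manifold into $X$, which has finitely many double points and is cylindrical at the negative end over a connected loose Legendrian submanifold.
If $n=3$, assume that the complement of its image has infinite Gromov width.
If the self-intersection number of $g$ is zero, then a compactly supported Hamiltonian regular homotopy connects $g$ to an exact Lagrangian embedding.

We take for $g$ the immersion $f_1|_L$ of Lemma~\ref{immcap}, completed by the backward Liouville trajectories of $\Lambda$.
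Its image is bounded in $\C^n$, so the complement contains arbitrarily large symplectic balls.
Thus the result applies.
The embedding which it provides is cylindrical over $\Lambda$ in a neighborhood of $T$.
After applying the forward Liouville flow for a long time, its image meets a neighborhood of $W$ exactly in the cylinder over $\Lambda$.
Let $L'$ be the part of this image outside $\operatorname{Int}W$.
Then $F\cup L'$ is the image of a totally real embedding $f\colon M\to\C^n$.
The Liouville flow, followed by the image of the Hamiltonian regular homotopy under that flow, connects $f_1$ to $f$ through totally real immersions fixed on $F$.

Suppose that a bounded curve $A$ is attached to $f(M)$.
Choose $c'>c$ such that $L'$ is cylindrical in $\{\Psi\leq c'\}$.
Take a smooth convex function $\kappa$ with $\kappa=0$ on $[0,c]$, $\kappa'>0$ on $(c,\infty)$, and $\kappa'=1$ on $[c',\infty)$.
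The function $\phi=\kappa(\Psi)$ is plurisubharmonic on $\C^n$, and strictly so outside $W$.
The form $d^c\phi$ vanishes on $F$.
On $L'$ it is equal to $d^c\Psi$, because both forms vanish on the cylindrical part.
A primitive of $d^c\Psi|_{L'}$ is constant near the connected boundary $\Lambda$, so it extends by a constant to a primitive of $d^c\phi$ on $f(M)$.
Lemma~\ref{stokes}~(2) now gives $A\subset W$.
Hence $A$ is attached to $f(M)\cap W=F$, which contradicts Theorem~\ref{filling}~(2).

The last assertion follows because every closed orientable $3$-manifold admits a totally real embedding into $\C^3$~\cite{Fo86}.
\end{proof}

\begin{remark}
For the torus $T^n$ with $n\geq3$, there is a real analytic example which needs no cap.
Complexifying a real analytic collar of a hypersurface $T^{n-1}\subset\R^n$, we obtain holomorphic coordinates $(\theta+is,w)\in(\C/\Z)^{n-1}\times\C$ near it.
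Take a vector $a\in\R^{n-1}$ which is not a real multiple of an integer vector, and consider the embedded totally real torus
\[
\bigl\{s=\eps(\cos t)\,a,\ w=\eps(\sin t+i\sin2t)\ \big|\ \theta\in T^{n-1},\ t\in\R/2\pi\Z\bigr\}.
\]
For small $\eps$, any attached bounded curve is relatively compact in the chart, since $T^{n-1}$ is polynomially convex.
The figure eight encloses zero signed area, so $d^c|w|^2$ is exact on this torus.
By Lemma~\ref{stokes}, an attached curve lies in $\{w=0,\ s\in\R a\}$.
As at the end of the proof of Theorem~\ref{filling}, it yields a closed orbit of the linear flow in the direction $a$, and there is none.
We do not know whether the embedding in Theorem~\ref{Main} can be made real analytic for every $M$.
\end{remark}

\end{document}
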